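\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{A Ratner-type theorem for hyperbolic random dynamics}
\author{Claude}
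\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stationary measures and orbit closures for finitely generated groups of $C^\infty$ diffeomorphisms of a closed manifold of any dimension. An ergodic hyperbolic stationary measure either admits an invariant subbundle with non-zero sum of exponents, or is invariant and absolutely continuous on a countable union of smooth submanifolds. Suppose that the random walk and its inverse are hyperbolic on average and expand the planes on which the invariant differential forms vanish. We then show that every ergodic stationary measure is a smooth volume on a closed immersed submanifold, that every orbit closure is such a submanifold, and that every orbit equidistributes in its closure. No homogeneous or affine structure is assumed, and submanifolds of intermediate dimension do occur. We give applications to symplectic random walks, to joinings of surface actions, and to K3 surfaces.
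\end{abstract}
\maketitle

\section{Introduction}

An Anosov diffeomorphism has invariant sets and invariant measures of fractional dimension. For many other actions such objects do not exist. The model statement is Ratner's theorem \cite{Ra2}: the ergodic measures and orbit closures of a unipotent flow are homogeneous. Benoist and Quint \cite{BQ1,BQ3} proved the corresponding statement for random walks with semisimple Zariski closure on homogeneous spaces (see \cite{BFLM} for tori). Eskin, Mirzakhani and Mohammadi \cite{EM,EMM} proved it for the action of $\mathrm{SL}(2,\R)$ on moduli space. In each of these theorems the phase space has a homogeneous or affine structure, which supplies the candidates for orbit closures in advance.

For a group of diffeomorphisms there is no list of candidates. Brown and Rodriguez Hertz \cite{BRH} treated surfaces. In the area-preserving case they showed that an ergodic hyperbolic stationary measure with random stable direction is finitely supported or is an ergodic component of area. Chung \cite{Ch} deduced that orbits of uniformly expanding area-preserving actions are finite or dense. In higher dimensions, Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH1} gave a general criterion for a stationary measure to be invariant, and described its conditional measures on stable and unstable manifolds. That paper, its sequel \cite{BEFRH2}, and the work of B\'enard and Zhang \cite{BZ} classify stationary measures of conservative actions under hypotheses which leave two possibilities: finite support or absolute continuity.

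The situation characteristic of Ratner's theorem is that of a measure of intermediate dimension. It arises already for the diagonal action on the square of a surface. Here one has to produce a submanifold out of the dynamics alone. It is conjectured in \cite[\S1.1]{BEFRH1}, where a partial result is also obtained, that a hyperbolic stationary measure of a symplectic walk which uniformly expands isotropic subspaces is an invariant measure on a smooth submanifold. For automorphism groups of complex surfaces, Cantat and Dujardin \cite{CD1,CD2} obtain totally real invariant surfaces when the group contains parabolic elements. Without parabolic elements, Roda \cite{Ro} shows that in the intermediate case the stable and unstable conditional measures live on jointly integrable curves.

In this article we construct these submanifolds. We first show that an ergodic hyperbolic stationary measure is absolutely continuous on a countable union of $C^\infty$ submanifolds, unless some invariant subbundle has non-zero sum of exponents. Under two finite-time expansion conditions, imposed on the walk and on its inverse, we then prove the full analogue of the theorems of Benoist and Quint. Ergodic stationary measures are smooth volumes on closed immersed submanifolds, there are countably many of them, and their supports are exactly the orbit closures. In the setting of \cite{BRH,Ch} this classifies joinings and shows that measurable conjugacies are smooth, in analogy with \cite{Ra1}.

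Our starting point is the description of conditional measures in \cite{BEFRH1}, which we use as a black box. The main new step is a counting argument, Proposition \ref{prop:main}. It says that two distinct sheets of an invariant measure are rarely close: a random word pulls them apart, whereas a random inverse word almost never brings two given sheets together. We apply it once to obtain rectifiability, and a second time to exclude branching. Between the two applications we bound all jets of the measure uniformly and show that it has no holes. We also use ideas of Journ\'e \cite{J}, interpolation of derivatives as in Yomdin theory \cite{Y}, the monotonicity formula for varifolds \cite{Al}, uniform estimates on random stable directions as in \cite{DK,Zh}, and Margulis functions as in \cite{EMa,BQ3,EMM}.

We do not treat zero exponents, and we do not prove the symplectic conjecture in full. Our results toward it (Corollary \ref{cor:symp}) require the expansion hypothesis for the inverse walk as well, which is automatic for symmetric walks. To obtain a \emph{closed} submanifold we also require hyperbolicity to be uniform on average.

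\section{Preliminary definitions}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d$. Let $\nu$ be a finitely supported probability measure on $\mathrm{Diff}^\infty(M)$, and let $\Gamma$ be the group generated by its support. We write $\nu^n$ for the convolution powers of $\nu$ and $\check\nu$ for its image under $f\mapsto f^{-1}$. We call $\nu$ \emph{symmetric} if $\nu=\check\nu$.

A probability measure $\mu$ on $M$ is \emph{stationary} if $\int f_*\mu\,d\nu(f)=\mu$, and \emph{invariant} if every element of $\Gamma$ preserves it. An ergodic stationary measure is \emph{hyperbolic} if it has no zero Lyapunov exponent. An \emph{invariant subbundle} is a $\mu$-measurable family of subspaces $S(x)\subset T_xM$ with $Df\,S(x)=S(fx)$ for all $f\in\supp\nu$ and $\mu$-a.e.\ $x$. The sum of its exponents is
\[
\Lambda(S)=\iint\log\Jac(Df|S(x))\,d\mu(x)\,d\nu(f).
\]
If $\mu$ is invariant, replacing $\nu$ by $\check\nu$ changes the sign of $\Lambda(S)$.

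We use two conditions on $\nu$. The first is hyperbolicity on average.
\begin{itemize}
\item[(H1)] There are $n\ge1$ and a closed $\Gamma$-invariant set $\cL$ of tangent planes of a fixed dimension in $[1,d-1]$, containing a plane at each point of $M$, such that for all $L\in\cL$
\[
\int\log\|(Df|L)^{-1}\|\,d\nu^n(f)<0,\qquad \int\log\|Df|TM/L\|\,d\nu^n(f)<0 .
\]
\end{itemize}
Given a set $\cA$ of differential forms, call a tangent plane $P\neq0$ \emph{null} if every form in $\cA$ of degree $\dim P$ vanishes on $P$.
\begin{itemize}
\item[(H2)] There are $n\geq1$ and a finite set $\cA$ of $\Gamma$-invariant $C^\infty$ forms, of degrees at least $2$, such that $\int\log\Jac(Df|P)\,d\nu^n(f)>0$ for every null plane $P$.
\end{itemize}
Neither condition depends on the metric, and each persists when $n$ is replaced by a multiple. Lines are always null, so (H2) includes \emph{uniform expansion}: $\int\log|Df\,v|\,d\nu^n>0$ for all unit vectors $v$. On a surface with an invariant area form, uniform expansion implies both conditions. When $\cA$ consists of a volume form, (H2) is uniform expansion in all dimensions less than $d$, as in \cite{BEFRH1}. When $\cA$ consists of the powers of a symplectic form, (H2) is the hypothesis of the symplectic conjecture (see Section \ref{sec:cor}).

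\begin{definition}
A probability measure $\mu$ on $M$ is an \emph{immersed volume} of dimension $k\ge0$ if $\mu=\iota_*m$, where
\begin{enumerate}
\item $Y$ is a closed $k$-manifold, possibly disconnected, with a $C^\infty$ action of $\Gamma$;
\item $m$ is a $\Gamma$-invariant measure on $Y$ with positive $C^\infty$ density;
\item $\iota\colon Y\to M$ is an equivariant $C^\infty$ immersion which is injective off a null set.
\end{enumerate}
\end{definition}

\section{Statement of results}

Our first theorem has no uniform hypothesis.

\begin{theorem}\label{thm:A}
Let $\mu$ be an ergodic, hyperbolic, $\nu$-stationary measure. Then either
\begin{enumerate}
\item there is an invariant subbundle $S\subset TM$ with $\Lambda(S)\ne0$, or
\item $\mu$ is invariant, and there are an integer $k\geq0$ and countably many $k$-dimensional $C^\infty$ submanifolds of $M$ whose union has full measure and on each of which $\mu$ is absolutely continuous with respect to $k$-dimensional volume.
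\end{enumerate}
In particular, {\rm(2)} holds for every ergodic hyperbolic invariant measure of a symmetric walk.
\end{theorem}

The next two theorems are the main results.

\begin{theorem}\label{thm:B}
Assume that $\nu$ and $\check\nu$ satisfy {\rm(H1)} and {\rm(H2)}. Then every ergodic $\nu$-stationary measure is an immersed volume $\iota_*m$.

If its dimension $k$ is positive, then $m=|\iota^*\alpha|$ for a linear combination $\alpha$ of the $k$-forms in $\cA$, and each $k$-form in $\cA$ pulls back to a constant multiple of $\iota^*\alpha$.
\end{theorem}

Here we use the same set $\cA$ for $\nu$ and $\check\nu$, as we may by taking a union.

\begin{theorem}\label{thm:C}
Assume that $\nu$ and $\check\nu$ satisfy {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}
\item For every $x\in M$, the orbit closure $\overline{\Gamma x}$ is the support of a unique ergodic immersed volume $\mu_x$. In particular it is a closed immersed $C^\infty$ submanifold.
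\item For every $x\in M$, the measures $\frac1N\sum_{n<N}\nu^n*\delta_x$ converge to $\mu_x$.
\item The ergodic stationary measures form a countable compact set. If $\mu_i\to\mu$ in this set, then $\supp\mu_i\subset\supp\mu$ for all large $i$.
\item Every closed $\Gamma$-invariant set is a finite union of orbit closures.
\end{enumerate}
\end{theorem}

\begin{remark}
One cannot replace immersed by embedded. For the group generated by $\mathrm{SL}(2,\Z)\times\mathrm{SL}(2,\Z)$ and the exchange of factors, $(\mathbb T^2\times0)\cup(0\times\mathbb T^2)$ is an orbit closure in $\mathbb T^2\times\mathbb T^2$.
\end{remark}

\section{Some applications}

The statements of this section are proved in Section \ref{sec:cor}.

\subsection{Symplectic random walks}

\begin{corollary}\label{cor:symp}
Suppose that $\Gamma$ preserves a symplectic form.
\begin{enumerate}
\item[(a)] Suppose that, for some $n$, $\int\log\Jac(Df|P)\,d\nu^n>0$ for every isotropic $P\ne0$, and likewise for $\check\nu$. Then every ergodic hyperbolic stationary measure is invariant. It is a constant multiple of the Liouville measure on a measurable subset of a countable union of $C^\infty$ symplectic submanifolds.
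\item[(b)] Suppose that, for some $n$, $\int\log\|(Df|L)^{-1}\|\,d\nu^n<0$ for every Lagrangian $L$, and likewise for $\check\nu$. Then every ergodic stationary measure is the normalized Liouville measure of a closed immersed symplectic submanifold, and the conclusions of Theorem \ref{thm:C} hold.
\end{enumerate}
\end{corollary}

Finite sets count as symplectic submanifolds. The hypothesis of (b) is $C^1$-open in the generators.

\subsection{Joinings of surface actions}

\begin{corollary}\label{cor:join}
Let a group $\Gamma$ act by $C^\infty$ diffeomorphisms on closed connected surfaces $M_1,\dots,M_q$, preserving area forms. Let $\nu$ be a finitely supported generating measure such that $\nu$ and $\check\nu$ are uniformly expanding on each $M_i$. Then Theorems \ref{thm:B} and \ref{thm:C} apply to the diagonal action on $M_1\times\dots\times M_q$. Moreover:
\begin{enumerate}
\item[(a)] every ergodic joining of the areas of $M_1$ and $M_2$ is either the product measure or the area of an immersed surface which finitely covers both factors;
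\item[(b)] every measurable equivariant map $M_1\to M_2$ agrees almost everywhere with a constant or with a $C^\infty$ covering map.
\end{enumerate}
\end{corollary}

Thus two such actions which are measurably isomorphic are $C^\infty$ conjugate.

\subsection{K3 surfaces}

\begin{corollary}\label{cor:K3}
Let $M$ be a complex K3 surface. Suppose that $\Gamma$ consists of automorphisms preserving the holomorphic $2$-form, and that $\nu$ and $\check\nu$ are uniformly expanding. Then every orbit closure is finite, a closed immersed totally real $C^\infty$ surface, or $M$. Every ergodic stationary measure is a smooth invariant volume on one of these.
\end{corollary}

No parabolic element is required.

\section{Background and notation}

We embed $M$ isometrically in some $\R^D$. Tangent planes become linear subspaces $V\subset\R^D$, and $y+V$ denotes the affine plane through $y$. The distance between two subspaces is the norm of the difference of their orthogonal projections. The letters $C,c$ denote positive constants which may change from line to line. A word of length $n$ in a fixed finite subset of $\Gamma$ has $C^r$ norm at most $e^{C_rn}$. The same holds for the maps it induces on the bundles used below.

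Let $\Sigma=(\supp\nu)^{\Z}$ with the measure $\PP=\nu^\Z$. For $\xi\in\Sigma$ and $n\in\Z$ let $f^n_\xi$ be the usual random composition, and let $F$ be the associated skew product on $\Sigma\times M$. If $\mu$ is invariant and ergodic, then so is $\PP\times\mu$ under $F$. We write $E^s_\xi(x),E^u_\xi(x)$ for the stable and unstable spaces, and $W^s_\xi(x),W^u_\xi(x)$ for the stable and unstable manifolds. We refer to \cite{LQ} for Pesin theory in this setting. We use in particular that, for a.e.\ $\xi$, the spaces $E^s_\xi$ and $E^u_\xi$ are H\"older continuous on sets of measure arbitrarily close to $1$, with an exponent independent of the set.

\subsection{Conditional measures and dimension}

The following is contained in the invariance and structure theorems for random walks of \cite{BEFRH1}.

\begin{theorem}[Brown--Eskin--Filip--Rodriguez Hertz]\label{thm:BEFRH}
Let $\mu$ be an ergodic $\nu$-stationary measure with $\Lambda(S)\geq0$ for every invariant subbundle $S$. Then $\mu$ is invariant. For a.e.\ $(\xi,x)$, the conditional measure of $\mu$ along $W^u_\xi(x)$ is the Haar measure on the orbit through $x$ of a connected unipotent group of subresonant transformations of $W^u_\xi(x)$. The same holds for stable manifolds.
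\end{theorem}

We use only that the conditional measures are supported on embedded $C^\infty$ submanifolds $U^s_\xi(x)\subset W^s_\xi(x)$ and $U^u_\xi(x)\subset W^u_\xi(x)$, on which they have smooth positive densities. We call these submanifolds \emph{leaves}. They are equivariant under $F$. We write $V^s_\xi(x),V^u_\xi(x)$ for their tangent spaces, $j_s,j_u$ for their dimensions, and
\[
k=j_s+j_u .
\]
If $\mu$ is also hyperbolic, the dimension formula of Liu and Xie \cite{LX} says that its pointwise dimension exists and is the sum of the dimensions of its stable and unstable conditional measures. Thus
\begin{equation}\label{eq:dim}
\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=k\quad\text{for $\mu$-a.e.\ $x$.}
\end{equation}

\subsection{Facts from real analysis}

\begin{theorem}[De Philippis--Rindler \cite{DR}; see also \cite{DMR}]\label{thm:DR}
Let $\eta$ be a finite measure on $\R^k$. Suppose that for $1\le i\le k$ it is an integral of measures which are absolutely continuous with respect to arc length on Lipschitz curves tangent to a cone $\mathcal C_i$. Suppose that any choice of non-zero vectors $v_i\in\mathcal C_i$ is a basis. Then $\eta$ is absolutely continuous with respect to Lebesgue measure.
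\end{theorem}

The next lemma is a standard consequence of Whitney's extension theorem.

\begin{lemma}\label{lem:whit}
Let $\Phi$ be a continuous vector-valued function on a compact set $A\subset\R^k$. Let $\beta>0$ be a non-integer and $m\in\mathbb N$. Suppose that for a.e.\ $p\in A$ and all small $r$ there is a polynomial $P_{p,r}$ of degree at most $m$ such that $|\Phi-P_{p,r}|\le C(p)r^\beta$ on a subset of $A\cap B(p,r)$, whose proportion in $B(p,r)$ tends to $1$ as $r\to0$. Then, off a set of arbitrarily small measure, $\Phi$ agrees with a $C^\beta$ function.
\end{lemma}

\begin{proof}
By Egorov's theorem the hypothesis holds uniformly for $p$ in a large compact subset. A polynomial of degree $m$ which is $O(r^\beta)$ on a fixed proportion of a ball of radius $r$ is $O(r^\beta)$ on the whole ball. This applies to $P_{p,r}-P_{p,r/2}$, and to $P_{p,r}-P_{q,r}$ when $|p-q|\le r$. Hence the derivatives of $P_{p,r}$ at $p$ of order $i<\beta$ converge at the rate $r^{\beta-i}$, and those of order $i>\beta$ are $O(r^{\beta-i})$. The limits satisfy Whitney's conditions, and the limit of order zero is $\Phi(p)$.
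\end{proof}

\begin{lemma}\label{lem:count}
Let $B\subset\R^D$ be a ball of radius $R$, and let $0<\rho<R$ and $b\ge1$. Suppose that $S\subset B$ is covered by $b(R/\rho)^j$ balls of radius $\rho$. Let $\mathcal Q$ be a family of affine $j$-planes. Suppose that for each $Q\in\mathcal Q$ at least $b^{-1}(R/\rho)^j$ such balls are needed to cover the points of $S$ within $\rho$ of $Q$. Then $\mathcal Q$ splits into at most $Cb^2$ classes such that, for $Q,Q'$ in the same class, $Q\cap3B$ lies within $Cb^3\rho$ of $Q'$. Here $C=C(D)$.
\end{lemma}

\begin{proof}
Use a grid of mesh $\rho$. To each $Q$ attach a set of $N\asymp b^{-1}(R/\rho)^j$ cubes, rounded up, which contain points of $S$ within $\rho$ of $Q$. All these sets lie in a set of $b'N$ cubes, where $1\le b'\le Cb^2$. Take a maximal subfamily whose sets have pairwise intersections of size at most $N/4b'$. By inclusion--exclusion it has fewer than $2b'$ members.

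Any $Q$ shares more than $N/4b'$ cubes with some member $Q'$. Then $\dist(\cdot,Q')\le C\rho$ on a proportion $cb^{-3}$ of $Q\cap3B$. This distance is the norm of an affine function, so it is at most $Cb^3\rho$ on all of $Q\cap3B$.
\end{proof}

\section{Main proposition}

Fix $k<d$ and let $G$ be the bundle of $k$-planes tangent to $M$. For $z=(y,V)\in G$ let $\cN_z$ be the orthogonal complement of $V$ in $T_yM$. We identify it with $T_yM/V$, so that $\Gamma$ acts linearly on the bundle $\cN$. We write this action as $g\cdot w$.

Let $\tau$ be a finitely supported \emph{symmetric} probability measure on $\Gamma$. Define a continuous function on $G$ by
\[
\varphi_\tau(z)=\min_{w\in\cN_z,\ |w|=1}\int\log|g\cdot w|\,d\tau(g).
\]
A word $g=g_n\cdots g_1$ is \emph{$\chi$-good at $z$} if $\sum_{0\le i<n}\varphi_\tau(g_i\cdots g_1z)\ge\chi n$. Along a $\tau$-random word, the increments of $\log|g_i\cdots g_1\cdot w|$ are bounded and have conditional expectation at least $\varphi_\tau$. By Azuma's inequality there is therefore $c_0=c_0(\tau,\chi)>0$ such that, for all $z$ and all $0\neq w\in\cN_z$,
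\begin{equation}\label{eq:azuma}
\tau^{\otimes n}\bigl\{g:\ g\text{ is $\tfrac\chi2$-good at $z$ and }|g\cdot w|\le e^{\chi n/4}|w|\bigr\}\le e^{-c_0n}.
\end{equation}

\begin{definition}
A set $\cZ\subset G$ is \emph{$(\theta,\eps)$-sparse} if the following holds for all small $R$. The elements of $\cZ$ based in any ball of radius $R$ split into at most $R^{-\eps}$ classes, and any $(y,V),(y',V')$ in the same class satisfy
\[
\dist(V,V')\le R^\theta,\qquad \dist(y',y+V)\le R^{1+\theta}.
\]
\end{definition}

\begin{proposition}\label{prop:main}
Given $\tau$, $\chi>0$ and $0<\theta\le\frac12$, there are $\kappa,\eps,a,b>0$ with the following property. Let $\mu$ be an invariant probability measure and let $\cZ$ be $(\theta,\eps)$-sparse. Let $\cZ_r$ be the set of $z\in G$ such that, for some integer $n\in[b|\log r|,2b|\log r|]$, a $\tau$-random word of length $n$ is $\chi$-good at $z$ and sends $z$ into $\cZ$ with probability at least $\frac23$. Let $X_r$ be the set of $x\in M$ for which some $(y,V)\in\cZ_r$ satisfies
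\[
|x-y|\le r,\qquad \dist(x,y+V)\ge r^{1+\kappa}.
\]
Then $X_r$ has outer measure at most $r^a$ for all small $r$.
\end{proposition}

\begin{proof}
Put $\kappa=\theta/10$ and $R=2r^{1-\kappa}$. Choose $b$ so small that words of length at most $2b|\log r|$ have $C^2$ norm on $M$, and Lipschitz norm on $G$ and on the unit ball bundle of $\cN$, at most $r^{-\kappa}$.

Partition $M$ into finitely many Borel sets of diameter at most $R/2$. For each of them choose a ball of radius $R$ containing its $R/2$-neighborhood, and one representative of each class of $\cZ$ over that ball. Every $x'\in M$ is thus assigned at most $R^{-\eps}$ representatives. For $z=(y,V)$ let $w(x,z)$ be the orthogonal projection of $x-y$ to $\cN_z$.

Let $x'\in M$ and let $h$ be a word of length $n$. Call the pair $(x',h)$ \emph{exceptional} if, for one of the representatives $z'$ assigned to $x'$, the word $h$ is $\frac\chi2$-good at $z'$ and
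\[
w(x',z')\ne0,\qquad |h\cdot w(x',z')|\le4|w(x',z')| .
\]
By \eqref{eq:azuma}, for each $x'$ and large $n$ the exceptional words have probability at most $R^{-\eps}e^{-c_0n}$.

Now let $x\in X_r$, with corresponding $z=(y,V)$ and $n$, and put $w=w(x,z)$. Then $|w|\ge\frac12r^{1+\kappa}$. By \eqref{eq:azuma}, with probability at least $\frac12$ a word $g$ of length $n$ is $\chi$-good at $z$ and satisfies $gz\in\cZ$ and $|g\cdot w|\ge|w|$. We claim that $(gx,g^{-1})$ is then exceptional.

We have $|gx-gy|\le R/2$. Let $z'$ be the representative assigned to $gx$ which lies in the class of $gz$, and put $w'=w(gx,z')$. Then $\dist(z',gz)\le CR^\theta$ and $|w'-w(gx,gz)|\le CR^{1+\theta}$. Taylor's formula gives $|w(gx,gz)-g\cdot w|\le Cr^{2-\kappa}$. Hence
\[
|w'-g\cdot w|\le CR^{1+\theta},\qquad |g^{-1}\cdot w'-w|\le Cr^{-\kappa}R^{1+\theta}.
\]
Both bounds are $o(r^{1+\kappa})$. So $w'\neq0$ and $|g^{-1}\cdot w'|\le2|w|\le4|w'|$. Along the inverse word, the orbits of $z'$ and $gz$ stay within $Cr^{-\kappa}R^\theta=o(1)$ of each other. The second orbit is that of $z$ under $g$, run backwards. Thus $g^{-1}$ is $\frac\chi2$-good at $z'$, which proves the claim.

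Since $\mu$ is invariant and $\tau$ is symmetric, the map $(x,g)\mapsto(gx,g^{-1})$ preserves $\mu\times\tau^{\otimes n}$. Summing over the possible values of $n$, we get
\[
\tfrac12\mu(X_r)\le\sum_{n\ge b|\log r|}R^{-\eps}e^{-c_0n}\le Cr^{c_0b-\eps}.
\]
Take $\eps=a=c_0b/3$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Let $\mu$ be ergodic, hyperbolic and stationary, with $\Lambda(S)=0$ for every invariant subbundle $S$. Theorem \ref{thm:BEFRH} and \eqref{eq:dim} apply. Put $V_\xi(x)=V^s_\xi(x)\oplus V^u_\xi(x)$.

\subsection{The tangent bundle of $\mu$}

\begin{lemma}\label{lem:sparse}
There is $\theta\in(0,\frac12]$ such that for a.e.\ $\xi$ and every $\eps>0$ there are compact sets $K\subset M$, of measure arbitrarily close to $1$, for which $\{(y,V_\xi(y)):y\in K\}$ is $(\theta,\eps)$-sparse.
\end{lemma}

\begin{proof}
Fix $\xi$ and omit it from the notation. Let $2\theta\le1$ be a H\"older exponent for $E^s$ and $E^u$, and let $\eps'>0$ be small. Choose $r_0>0$ and compact sets $K_0\supset K_1\supset K_2=K$ of measure close to $1$ such that, for $r\le r_0$:
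\begin{itemize}
\item on $K_0$ the spaces $E^s,E^u$ are $2\theta$-H\"older and uniformly transverse, and the leaves contain discs of uniform size and bounded curvature;
\item $r^{k+\eps'}\le\mu(B(y,r))\le r^{k-\eps'}$ for $y\in K_0$;
\item for $y\in K_{i+1}$, the set $K_i$ fills at least half of the disc of radius $r$ about $y$ in each of $U^s(y)$ and $U^u(y)$.
\end{itemize}
Let $B$ be a ball of radius $R$ containing a point $x\in K$, and put $\rho=R^{1+2\theta}$. By the second property, $K_0\cap3B$ is covered by $CR^{-3\eps'}(R/\rho)^k$ balls of radius $\rho$.

Let $\pi^s$ be the projection of $\R^D$ onto $E^s(x)$ along $E^u(x)\oplus T_xM^\perp$. For $y\in K_1\cap2B$, the $R$-disc about $y$ in $U^u(y)$ is mapped by $\pi^s$ to within $C\rho$ of $\pi^sy$. At least $c(R/\rho)^{j_u}$ balls of radius $\rho$ are needed to cover its intersection with $K_0$. Therefore $S=\pi^s(K_1\cap2B)$ is covered by $CR^{-3\eps'}(R/\rho)^{j_s}$ balls of radius $\rho$.

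For $y\in K\cap B$, the $R$-disc about $y$ in $U^s(y)$ is mapped by $\pi^s$, with bounded distortion, to within $C\rho$ of the affine plane $Q^s(y)=\pi^s(y+V^s(y))$. Half of this disc is mapped into $S$. By Lemma \ref{lem:count}, the planes $Q^s(y)$ fall into $CR^{-6\eps'}$ classes of diameter $CR^{-9\eps'}\rho$. The same holds for the planes $Q^u(y)$ defined by exchanging $s$ and $u$.

The pair $(Q^s(y),Q^u(y))$ determines $(y+V(y))\cap3B$ up to an error $C\rho$. Intersecting the two partitions proves the lemma when $\eps'$ is small enough.
\end{proof}

\begin{lemma}\label{lem:V}
The space $V_\xi(x)$ is almost surely independent of $\xi$. It therefore defines an invariant subbundle $V$.
\end{lemma}

\begin{proof}
Fix $\xi$ and take $K$ as in Lemma \ref{lem:sparse}, with $\eps<\theta$ and with $V_\xi$ continuous on $K$. For a.e.\ $\xi'$, almost every $x\in K$ is a density point of $K$ in $U^s_{\xi'}(x)$. For small $R$, one of the classes over $B(x,R)$ then fills a proportion $cR^\eps$ of the $R$-disc about $x$ in this leaf. Let $y$ belong to that class.

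On a proportion $cR^\eps$ of the $R$-disc in $x+V^s_{\xi'}(x)$, the distance to $y+V_\xi(y)$ is at most $CR^{1+\theta}$. It is therefore at most $CR^{1+\theta-\eps}$ on the whole disc. Letting $R\to0$ gives $V^s_{\xi'}(x)\subset V_\xi(x)$. Likewise $V^u_{\xi'}(x)\subset V_\xi(x)$, so $V_{\xi'}(x)=V_\xi(x)$. Invariance follows from the equivariance of the leaves.
\end{proof}

\subsection{Flatness to first order}

We show that there is $\kappa\in(0,1)$ such that, on sets of measure arbitrarily close to $1$,
\begin{equation}\label{eq:flat}
\dist(x,y+V(y))\le C|x-y|^{1+\kappa}.
\end{equation}
This is trivial if $k=d$, so let $k<d$. Let $\hat\mu$ be the lift of $\mu$ to $G$ by $x\mapsto(x,V(x))$. The next lemma is an argument of Furstenberg and Kifer \cite{FK}.

\begin{lemma}
There is a finitely supported symmetric $\tau$ which generates $\Gamma$ and satisfies $\int\varphi_\tau\,d\hat\mu>0$.
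\end{lemma}

\begin{proof}
The definition of $\varphi_\tau$ makes sense without symmetry, and it is concave in $\tau$. It suffices to show that $\int\varphi_{\nu^n}\,d\hat\mu>0$ for all large $n$. The same then holds for $\check\nu$, and we take $\tau=\frac{1-t}2(\nu^n+\check\nu^n)+\frac t2(\nu+\check\nu)$ with $t>0$ small.

Suppose that the inequality fails for infinitely many $n$. For each such $n$, lift $\hat\mu$ to the projectivization of $\cN$ by a measurable choice of minimizing direction, and average this lift over the first $n$ steps of the walk. A limit is a stationary measure $\eta$ above $\hat\mu$ with $\iint\log(|f\cdot w|/|w|)\,d\nu\,d\eta\le0$. We may take $\eta$ ergodic.

The spans of the supports of the fiber measures of $\eta$ form a non-zero invariant subbundle of $TM/V$. By Birkhoff's theorem its exponents are non-positive, and by hyperbolicity they are negative. Its preimage $S\subset TM$ has $\Lambda(S)<\Lambda(V)=0$, a contradiction.
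\end{proof}

Apply Proposition \ref{prop:main} with this $\tau$, with $\chi=\frac12\int\varphi_\tau\,d\hat\mu$, and with the set $\cZ$ given by Lemma \ref{lem:sparse} for some $K$ with $\mu(K)>0.9$. By Birkhoff's theorem, for a.e.\ $y$ we have $(y,V(y))\in\cZ_r$ for all small $r$. By the Borel--Cantelli lemma, a.e.\ $x$ lies outside $X_r$ for all small dyadic $r$. On a set where both statements hold uniformly we obtain \eqref{eq:flat}.

If $k=0$, then \eqref{eq:flat} says that $\mu$ is atomic, and the theorem is proved. Assume that $k>0$.

\subsection{Absolute continuity}

Fix a typical $\xi$. Up to a null set, $M$ is a countable union of small compact pieces on which \eqref{eq:flat} holds and on which $V^s_\xi$ and $V^u_\xi$ are nearly constant. In a suitable chart $\R^k\times\R^{d-k}$ of $M$, such a piece is the graph of a Lipschitz function $\Phi$ over a compact set $A\subset\R^k$.

Fiber small discs in the stable leaves by curves in $j_s$ independent directions, and small discs in the unstable leaves by curves in $j_u$ independent directions. The conditional measures on these curves are absolutely continuous. Restricting to the piece and projecting to $\R^k$, we are in the situation of Theorem \ref{thm:DR}. So the projection of $\mu$ to $A$ is absolutely continuous. After passing to smaller pieces, it is equivalent to Lebesgue measure on $A$.

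\subsection{Higher regularity}

By \eqref{eq:flat} and Lemma \ref{lem:whit}, $\Phi$ agrees with a $C^{1+\kappa}$ function off a set of small measure. Hence $V$ is $\kappa$-H\"older on large sets. The spaces $V^s_\xi$ and $V^u_\xi$ are the projections of $V$ to $E^s_\xi$ and $E^u_\xi$. So they are $\gamma$-H\"older on large sets, for some $\gamma\in(0,1)$. We choose $\gamma$ so that no number $1+\kappa+i\gamma$, $i\in\mathbb N$, is an integer.

The following step is a measurable version of Journ\'e's argument \cite{J}.

\begin{claim}
Suppose that $\Phi$ agrees on $A$ with a $C^\beta$ function, where $\beta=1+\kappa+i\gamma$. Then it agrees with a $C^{\beta+\gamma}$ function off a set of arbitrarily small measure.
\end{claim}

\begin{proof}
We denote the $C^\beta$ extension by $\Phi$ as well. Fix an integer $m\ge\beta+\gamma$. Let $A_1\subset A$ be a large compact set over which $V^s_\xi$ and $V^u_\xi$ are $\gamma$-H\"older, the leaves have uniform size and bounded $C^{m+1}$ geometry, and the density of the piece along the leaves tends to $1$ uniformly.

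Let $p$ be a density point of $A_1$. Write $\R^k=\R^{j_s}\times\R^{j_u}$, where the factors are the projections of $V^s_\xi$ and $V^u_\xi$ at the point over $p$. We call them horizontal and vertical. Let $P$ be the Taylor polynomial of $\Phi$ at $p$. The function $\psi=\Phi-P$ has Lipschitz constant $O(r^{\beta-1})$ on $B(p,Cr)$.

Let $q\in A_1$ lie in the cube of radius $r$ about $p$. Parametrize the stable leaf through $(q,\Phi(q))$ as $t\mapsto(q+t+e(t),g(t))$, with $t$ horizontal and $e(t)$ vertical. Then $|e(t)|\le Cr^{1+\gamma}$ for $|t|\le Cr$. For a proportion $1-o(1)$ of these $t$ the point of the leaf belongs to the piece, and then
\[
\psi(q+t)=\psi(q+t+e(t))+O(r^{\beta+\gamma})=g(t)-P(q+t+e(t))+O(r^{\beta+\gamma}).
\]
The main term on the right is bounded in $C^{m+1}$. Thus, on every horizontal slice of the cube which meets $A_1$, the function $\psi$ is within $O(r^{\beta+\gamma})$ of a polynomial of degree $m$ at a proportion $1-o(1)$ of the points. The same holds for vertical slices. Call a point of the cube good if both approximations hold at it. The good points have proportion $1-o(1)$.

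By Fubini's theorem we can choose horizontal coordinates $t_1,\dots,t_I$ with two properties. They are interpolation nodes for polynomials of degree $m$, with Lagrange polynomials $l_i$ bounded on the cube independently of $r$. Each slice $\{t_i\}\times\R^{j_u}$ consists of good points up to a proportion $o(1)$. Let $Q_i$ be the polynomial approximating $\psi$ on this slice. For a proportion $1-o(1)$ of the points $(t,s)$ of the cube,
\[
\psi(t,s)=\sum_il_i(t)\psi(t_i,s)+O(r^{\beta+\gamma})=\sum_il_i(t)Q_i(s)+O(r^{\beta+\gamma}).
\]
The claim follows from Lemma \ref{lem:whit}.
\end{proof}

Apply the claim repeatedly, with summable losses. We obtain a large compact subset of $A$ on which $\Phi$ agrees with a $C^\beta$ function for every $\beta$. At its density points, the Taylor polynomials of these functions are compatible with each other. On a compact set of density points they form a $C^\infty$ Whitney field, which extends to a $C^\infty$ function. This proves Theorem \ref{thm:A}.\qed

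\medskip
Let $S_1,S_2,\dots$ be the submanifolds so obtained. Two smooth $k$-manifolds have the same jets at almost every point of their intersection. So for $\mu$-a.e.\ $x$ the $m$-jet $J^m(x)$ of a manifold $S_i$ through $x$ is well defined. It is $\Gamma$-equivariant, and $J^1(x)=(x,V(x))$.

\section{Preparations for the proof of Theorem \ref{thm:B}}

\subsection{The invariant form}

\begin{lemma}\label{lem:form}
Assume that $\nu$ and $\check\nu$ satisfy {\rm(H2)}, and let $\mu$ be ergodic and stationary. Then $\mu$ is invariant, and $\Lambda(S)=0$ for every invariant subbundle $S$.

Suppose also that $\mu$ is hyperbolic and $k>0$. Then there are $\delta>0$ and a linear combination $\alpha$ of the $k$-forms in $\cA$ with the following properties:
\begin{enumerate}
\item $\|\alpha|_{V(x)}\|\ge\delta$ almost everywhere;
\item every $k$-form in $\cA$ is a constant multiple of $\alpha$ on $V$;
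\item $\mu$ is the restriction of the measure $|\alpha|$ to a measurable subset of $\bigcup S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a plane $P$ with unit multivector $\mathbf v$, let $\mathbf a(P)$ be the vector of values on $\mathbf v$ of the forms in $\cA$ of degree $\dim P$. It is defined up to sign, and
\begin{equation}\label{eq:a}
\mathbf a(Df\,P)=\pm\,\mathbf a(P)/\Jac(Df|P).
\end{equation}
Let $S\neq0$ be an invariant subbundle. By ergodicity it is null almost everywhere or almost nowhere. In the first case $\Lambda(S)>0$ by (H2). In the second, the bounded function $\log\Jac(Df|S)$ is a measurable coboundary, so $\Lambda(S)=0$. By Theorem \ref{thm:BEFRH}, $\mu$ is invariant. In the first case (H2) for $\check\nu$ now gives $\Lambda(S)<0$, so this case does not occur.

Let $\mu$ be hyperbolic with $k>0$. Then $V$ is defined and is almost nowhere null. By (H2) and compactness there are $t,\delta>0$ such that $\int\Jac(Df|P)^{-t}\,d\nu^n<1$ whenever $|\mathbf a(P)|<\delta$. By \eqref{eq:a}, the function $u=\min(|\mathbf a|,\delta)^t$ satisfies $\int u(Df\,P)\,d\nu^n\le u(P)$, with strict inequality where $0<|\mathbf a|<\delta$. Integrating against the invariant measure $\hat\mu$ shows that $|\mathbf a(V)|\ge\delta$ almost everywhere.

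The line spanned by $\mathbf a(V(x))$ is an invariant function of $x$, hence constant. This gives a form $\alpha$ satisfying (1) and (2). We may assume that $\bigcup S_i$ is $\Gamma$-invariant. The density of $\mu$ with respect to the invariant measure $|\alpha|$ on $\bigcup S_i$ is then invariant, hence $\mu$-a.e.\ constant. Rescaling $\alpha$ gives (3).
\end{proof}

If $V$ is a $k$-plane with $\alpha|_V\ne0$, then
\[
N(V)=\{w:\ \alpha(w,v_2,\dots,v_k)=0\text{ for all }v_2,\dots,v_k\in V\}
\]
is a complement to $V$. It depends smoothly and equivariantly on $V$. By Lemma \ref{lem:form}(1), it is uniformly transverse to $V$ on $\supp\hat\mu$.

\subsection{Uniform estimates on stable directions}

In the rest of this section and in Section \ref{sec:B}, $\nu$ and $\check\nu$ satisfy (H1) and (H2). We replace $\nu$ by $(1-t)\nu^n+t\nu$, with $t>0$ small. This keeps $\Gamma$ unchanged and keeps stationary measures stationary, and it allows us to assume that $n=1$ in both conditions.

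\begin{lemma}\label{lem:unif}
For every $x\in M$ and a.e.\ $\xi$ there is a subspace $E^s_\xi(x)$ whose vectors are contracted exponentially, while all other vectors are expanded exponentially. There are $\lambda,C,c>0$ such that for all $x$ and all $L\in\cL$ based at $x$:
\begin{enumerate}
\item $\|Df^n_\xi|E^s_\xi(x)\|\le e^{-\lambda n}$ and $\|(Df^n_\xi|L)^{-1}\|\le e^{-\lambda n}$ with probability at least $1-Ce^{-cn}$;
\item $E^s_\xi(x)$ is complementary to $L$, and $\PP\{\angle(E^s_\xi(x),L)<\delta\}\le C\delta^c$ for all $\delta>0$;
\item $\PP\{\dist(E^s_\xi(x),E^s_\xi(y))>r^c\}\le Cr^c$ whenever $|x-y|\le r$.
\end{enumerate}
Every ergodic invariant measure is hyperbolic, and $E^u_\xi(x)\in\cL$ almost everywhere. The corresponding statements hold with time reversed.
\end{lemma}

\begin{proof}
Let $L_n=Df^n_\xi L$. In the splittings $L_n\oplus L_n^\perp$ the derivative is block triangular. Let $A_n,D_n$ be the diagonal blocks of $Df^n_\xi$, and let $b_n$ be the off-diagonal block of the step from time $n$ to time $n+1$. By (H1), compactness and the Markov property, there is $t\in(0,1)$ such that $\|A_n^{-1}\|^t$ and $\|D_n\|^t$ have expectation at most $e^{-cn}$. Hence
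\[
T=-\sum_{n\ge0}A_{n+1}^{-1}b_nD_n\colon L^\perp\to L
\]
converges almost surely, and $\|T\|^{t/2}$ has bounded expectation. The map $Df^n_\xi$ sends the graph of $T$ to the graph of the analogous operator $T_n$ at time $n$. Its norm on this graph is at most $\|D_n\|(1+\|T_n\|)$. Taking $E^s_\xi(x)$ to be the graph of $T$ gives the first assertion, (1) and (2).

For (3), let $n$ be a small multiple of $|\log r|$, so that the derivatives of $f^n_\xi$ at $x$ and $y$ differ by at most $e^{-\lambda n}$. Suppose that the bounds in (1) hold at both points. Project a unit vector of $E^s_\xi(y)$ to $T_xM$ and write it as $l+e$, with $l\in L$ and $e\in E^s_\xi(x)$. Then $e^{\lambda n}|l|-e^{-\lambda n}(1+|l|)\le Ce^{-\lambda n}$, so $|l|\le Ce^{-2\lambda n}$.

Finally, let $x\mapsto L(x)$ be a measurable section of $\cL$. It is almost surely transverse to $E^s$, so $Df^n_\xi L(x)$ is asymptotic to the unstable space at $F^n(\xi,x)$. Since $\cL$ is closed and $F$ preserves $\PP\times\mu$, we get $E^u\in\cL$ almost everywhere.
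\end{proof}

Fix an ergodic stationary measure $\mu$. By Lemmas \ref{lem:form} and \ref{lem:unif}, conclusion (2) of Theorem \ref{thm:A} holds. If $k=0$, then $\mu$ is uniform on a finite orbit. Assume from now on that $k>0$.

\subsection{Jets along the leaves}

Let $\cJ^m$ be the bundle of $m$-jets of $k$-submanifolds of $M$ on whose tangent plane $\alpha$ does not vanish. Let $Z^m\subset\cJ^m$ be the support of $J^m_*\mu$. By Lemma \ref{lem:form}, $Z^1$ is compact.

We embed $\cJ^m$ in a vector bundle on which $\Gamma$ acts linearly. A jet at $x$ with tangent plane $V$ determines the space of those distributions of order at most $m$, supported at $x$, which factor through restriction to the submanifold. This space determines the jet. It has a natural filtration with quotients $\mathrm{Sym}^iV$, $0\le i\le m$. Its top exterior power is therefore canonically a tensor power of $\bigwedge^kV$, and the $k$-vector $\mathbf v$ with $\alpha(\mathbf v)=1$ gives a generator. We obtain a smooth equivariant embedding of $\cJ^m$ into an exterior power $\cE_m$ of the bundle of distributions of order at most $m$. Let $\sigma_m$ be the invariant measurable section of $\cE_m$ corresponding to $J^m$.

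\begin{lemma}\label{lem:smooth}
On almost every leaf, $\sigma_m$ agrees almost everywhere with a $C^\infty$ section.
\end{lemma}

\begin{proof}
We treat stable leaves. By Theorem \ref{thm:A}, $\sigma_m$ agrees with a smooth section $\tilde\sigma$ of $\cE_m$ on a compact set $K$ with $\mu(K)>0.9$. Fix $r\in\mathbb N$ and a much larger integer $\ell$. Choose $K'\subset\Sigma\times M$, of measure greater than $\frac12$, such that for $(\xi,x)\in K'$ the point $x$ is a density point of $K$ in $U^s_\xi(x)$, and this leaf contains a disc about $x$ of fixed size and bounded $C^\ell$ geometry.

Let $(\xi,x)$ be typical, and let $n_1<n_2<\cdots$ be the times of its visits to $K'$. Then $n_{i+1}-n_i=o(n_i)$. Let $U_0$ be a small disc about $x$ in its leaf, so that $f^n_\xi U_0$ has intrinsic diameter at most $Ce^{-cn}$. Let $h_i$ be the word leading from time $n_i$ to time $n_{i+1}$.

The section $h_i^*\tilde\sigma-\tilde\sigma$ has $C^\ell$ norm $e^{o(n_i)}$. It vanishes on a subset of the leaf which has density one at $f^{n_i}_\xi x$, so it is flat along the leaf at that point. By Taylor's formula, its leafwise derivatives of order at most $r$ on $f^{n_i}_\xi U_0$ are bounded by $e^{o(n_i)-(\ell-r)cn_i}$. Pulling back to $U_0$ costs a factor $e^{Cn_i}$, with $C$ independent of $\ell$. For $\ell$ large, the sections $(f^{n_i}_\xi)^*\tilde\sigma$ therefore converge in $C^r(U_0)$.

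For a.e.\ $y\in U_0$ we have $f^{n_i}_\xi y\in K$ for infinitely many $i$, by Birkhoff's theorem. So the limit equals $\sigma_m$ almost everywhere. Since $r$ is arbitrary, $\sigma_m$ has a smooth version on $U_0$. By equivariance and recurrence it has one on the whole leaf.
\end{proof}

We use these smooth versions from now on. At a.e.\ $x\in S_i$, the set where $J^m$ is the jet of $S_i$ has density one along both leaves. Hence:
\begin{equation}\label{eq:hor}
\text{the leafwise derivatives of $J^m$ at $x$ are those of the $m$-jet of $S_i$.}
\end{equation}

\subsection{Uniform geometry of the leaves}

Fix $m\ge1$ and an integer $\ell\ge2$, to be chosen large in terms of $m$. We work in exponential coordinates at $x$, which also trivialize $\cE_m$, and we use the equivariant splitting
\[
T_xM=V^s_\xi(x)\oplus V^u_\xi(x)\oplus N(V(x)).
\]
Call a radius $\rho$ \emph{$s$-admissible} at $(\xi,x)$ if $U^s_\xi(x)$ contains a graph
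\[
\{v+g(v)+h(v):\ v\in V^s_\xi(x),\ |v|<\rho\},\qquad g(v)\in V^u_\xi(x),\quad h(v)\in N(V(x)),
\]
passing through the origin, such that for $1\le i\le\ell$
\[
\rho^{i-1}|D^ig|\le1,\qquad\rho^{i-1}|D^ih|\le1,\qquad\rho^i|D^i\sigma_m|\le1,\qquad\rho|D\psi|\le1 .
\]
Here $e^{\psi}$ is the density of the conditional measure with respect to $dv$, and $\sigma_m$ is regarded as a function of $v$. If $\rho$ is admissible, so is every smaller radius. By Lemma \ref{lem:smooth}, at almost every point some radius is admissible. We define \emph{$u$-admissible} radii in the same way.

\begin{proposition}\label{prop:geom}
For every $m\geq1$ the set $Z^m$ is compact. There are $\ell,C,c$, depending on $m$, such that for $\mu$-a.e.\ $x$ and all $r>0$
\[
\PP\{\xi:\ r\text{ is both $s$- and $u$-admissible at }(\xi,x)\}\ge1-Cr^c .
\]
\end{proposition}

\begin{proof}
We argue by induction on $m$. Assuming that $Z^m$ is compact, we prove the estimate and then the compactness of $Z^{m+1}$. By assumption $\sigma_m$ is bounded. It is enough to treat stable leaves.

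\emph{One block.} Say that a block of length $n$ starting at $(\xi,x)$ is \emph{regular} if $A=D_xf^n_\xi$ satisfies $\|A|E^s\|\le e^{-\lambda n}$ and $\|(A|E^u)^{-1}\|\le1$, and if $\angle(E^s,E^u)\ge e^{-n}$ at both ends. We claim that there is $C_1$ with the following property for all large $n$:
\begin{itemize}
\item[$(*)$] if the block is regular and $\rho\le e^{-C_1n}$ is admissible at $F^n(\xi,x)$, then $e^{\lambda n/4}\rho$ is admissible at $(\xi,x)$.
\end{itemize}
Put $\rho_1=e^{3\lambda n/4}\rho$ and $\rho_2=e^{\lambda n/4}\rho$. Suppose first that $f^n_\xi$ is the linear map $A$ in our coordinates, and that it acts on $\cE_m$ by a constant matrix $\hat A$. Since $A$ preserves the splitting, the preimage of the graph contains a graph over $\{|v|<\rho_1\}$, with data
\[
g_0=A^{-1}g\circ A,\quad h_0=A^{-1}h\circ A,\quad \sigma^0=\hat A^{-1}\sigma_m\circ A,\quad\psi_0=\psi\circ A+\mathrm{const}.
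\]
We have $\|\hat A^{-1}\|\le e^{C_2n}$, where $C_2$ depends on $m$ but not on $\ell$. Choose $\ell\ge4C_2/\lambda$. Then on $\{|v|<\rho_1\}$
\begin{equation}\label{eq:block}
\rho_2^{i-1}|D^ig_0|\le e^{-\lambda n},\qquad\rho_2|D\psi_0|\le e^{-3\lambda n/4},\qquad\rho_1^\ell|D^\ell\sigma^0|\le e^{C_2n-\ell\lambda n/4}\le1 .
\end{equation}

In general, after rescaling by $\rho$, the inverse of $f^n_\xi$ differs from $A^{-1}$ by at most $\rho e^{Cn}$ in the $C^\ell$ norm. Its action on $\cE_m$ differs from a constant matrix by the same amount, and the projections of the splitting have norm at most $Ce^n$. Take $C_1$ large in terms of $\ell$. By the inverse function theorem the preimage again contains a graph over $\{|v|<\rho_1\}$, and \eqref{eq:block} holds up to a factor $2$ and an additive error $e^{-n}$.

Now $\sigma^0$ is bounded, because it is again the section $\sigma_m$. Interpolating between this bound and the last bound in \eqref{eq:block} gives $\rho_1^i|D^i\sigma^0|\le C$ for $i\le\ell$. Therefore
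\[
\rho_2^i|D^i\sigma^0|\le Ce^{-\lambda n/2}\qquad(1\le i\le\ell).
\]
For $|v|<\rho_2$, the plane $V$ at the point of the leaf over $v$ is then the graph of a linear map $T(v)\colon V(x)\to N(V(x))$. This map is a smooth function of $\sigma^0(v)$ and vanishes at $v=0$. So $\rho_2^i|D^iT|\le Ce^{-\lambda n/2}$ for $0\le i\le\ell$. The leaf is tangent to $V$, that is,
\[
Dh_0=T\circ(\mathrm{Id}+Dg_0).
\]
This gives $\rho_2^{i-1}|D^ih_0|\le Ce^{-\lambda n/2}$, and $(*)$ follows.

\emph{Iteration.} Given a small $r_0=r$, define
\[
n_i=\lfloor|\log r_i|/C_1\rfloor,\qquad r_{i+1}=e^{-\lambda n_i/4}r_i,\qquad t_i=n_0+\dots+n_{i-1}.
\]
If the first $i$ blocks $[t_j,t_{j+1}]$ are regular and $r_i$ is admissible at $F^{t_i}(\xi,x)$, then $(*)$ shows that $r$ is admissible at $(\xi,x)$.

The unstable space at any time is determined by $x$ and the earlier letters, and it belongs to $\cL$. By Lemma \ref{lem:unif}, for a.e.\ $x$ the $j$th block therefore fails to be regular with probability at most $Ce^{-cn_j}$. The sum of these probabilities is at most $Cr^c$. The probability that $r_i$ is not admissible at $F^{t_i}(\xi,x)$ is a function of $x$ which tends to $0$ in $L^1(\mu)$, because $F$ preserves $\PP\times\mu$ and $r_i\to0$. Its lower limit is thus zero almost everywhere. This proves the estimate.

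\emph{The next jet.} By the estimate and Lemma \ref{lem:unif}(2), there is $\delta>0$ such that for a.e.\ $x$, with positive probability,
\begin{equation}\label{eq:good}
\delta\text{ is both $s$- and $u$-admissible, and }\angle(E^s_\xi(x),E^u_\xi(x))\ge\delta .
\end{equation}
By \eqref{eq:hor}, the derivative at $x$ of the $m$-jet of $S_i$ is then bounded on $V^s_\xi(x)$ and on $V^u_\xi(x)$, hence on $V(x)$. This says that $J^{m+1}(x)$ lies in a fixed compact set.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Fix finitely many charts $\R^k\times\R^{d-k}$ of $M$ such that each element of $Z^1$ lies well inside one of them and has slope at most $\frac12$ over $\R^k$ there. In such a chart we write a jet as $(p,P)$, where $p\in\R^k$ and $P\colon\R^k\to\R^{d-k}$ is the Taylor polynomial at $p$.

\subsection{Moving within the support}

\begin{lemma}\label{lem:move}
For each $m\ge1$ there are $C_*,r_*>0$ with the following property. If $(p,P)\in Z^m$ has slope at most $1$ and $|q-p|\le r_*$, then there is $(q,Q)\in Z^m$ with
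\[
|Q-P|\le C_*|q-p|^{m+1}\quad\text{on the closed ball }\bar B(p,|q-p|).
\]
\end{lemma}

\begin{proof}
Let $P_p$ be the Taylor polynomial of degree $m$ of a smooth function $\Phi$. The derivative of $p\mapsto P_p(p')$ in a direction $v$ is $\frac1{m!}D^{m+1}\Phi(p)(v,(p'-p)^m)$. Since $Z^{m+1}$ is compact, \eqref{eq:hor} shows that along almost every leaf
\begin{equation}\label{eq:tame}
|\partial_vP(p')|\le C|v|\,|p'-p|^m .
\end{equation}
This holds at almost every point of the leaf, hence at every point by continuity. For the same reason the lift of the leaf by $J^m$ lies in $Z^m$.

Let $(p,P)=J^m(x)$, with $x$ typical and slope at most $2$, and take $\xi$ as in \eqref{eq:good}. The projections of $V^s_\xi(x)$ and $V^u_\xi(x)$ to $\R^k$ are uniformly transverse complements. So the orthogonal projection of $q-p$ to one of them has length at least $c|q-p|$. Move along the corresponding leaf by this vector. By \eqref{eq:tame} we reach $(p_1,P_1)\in Z^m$ with
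\[
|q-p_1|\le(1-c)|q-p|,\qquad|P_1(p')-P(p')|\le C|q-p|\,(|p'-q|+|q-p|)^m
\]
for all $p'$. By compactness such a step can be made from every point of $Z^m$ of slope less than $2$. Iterate, and sum the geometric series.
\end{proof}

\subsection{Mass of balls}

\begin{proposition}\label{prop:ahlfors}
There is $C$ such that $C^{-1}r^k\le\mu(B(x,r))\le Cr^k$ for all $x\in\supp\mu$ and $0<r\le1$.
\end{proposition}

\begin{proof}
It suffices to treat $\mu$-typical $x$ and small $r$. Let $\zeta$ be a smooth non-increasing function which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Put $X(y)=\zeta(|y-x|/r)(y-x)$, so that $|DX|\le C$. Let $\Pi(y)$ be the orthogonal projection onto $V(y)$. We first show that
\begin{equation}\label{eq:var}
\Bigl|\int\tr(DX(y)\,\Pi(y))\,d\mu(y)\Bigr|\le Cr^c\mu(B(x,r)).
\end{equation}

Given $\xi$, call $y\in B(x,r)$ good if $\sqrt r$ is $s$- and $u$-admissible at $(\xi,y)$ for $m=1$, and if $E^s_\xi(y),E^u_\xi(y)$ are $r^c$-close to $E^s_\xi(x),E^u_\xi(x)$. By Proposition \ref{prop:geom}, Lemma \ref{lem:unif} and Fubini's theorem, we can fix a typical $\xi$ such that $\angle(E^s_\xi(x),E^u_\xi(x))\ge\delta$ and the points which are not good have measure at most $Cr^c\mu(B(x,r))$.

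Let $\pi^s_y,\pi^u_y$ be the projections onto $E^s_\xi(y),E^u_\xi(y)$ in the splitting $\R^D=E^s_\xi(y)\oplus E^u_\xi(y)\oplus T_yM^\perp$. On $B(x,r)$ we have $\Pi=\pi^s_x\Pi+\pi^u_x\Pi+O(r)$. By symmetry it suffices to bound the integral of $\tr(DX\,\pi^s_x\Pi)$.

Disintegrate $\mu$ along the connected components of the intersections of stable leaves with $B(x,r)$. We may discard the components without good points. Let $\Delta$ be a component containing a good point $y_0$. It lies in the admissible graph at $y_0$, over a set of diameter $O(r)$. On $\Delta$, up to errors $O(\sqrt r)$, the tangent space is $V^s_\xi(y_0)$, the projection $\Pi$ is $\Pi(y_0)$, and the function $\psi$ is constant. Moreover $\pi^s_x\Pi(y_0)$ is within $Cr^c$ of the linear map $H=\pi^s_{y_0}\Pi(y_0)$, which takes values in $V^s_\xi(y_0)$. Now
\[
\tr(DX\,H)=\sum_i\langle\partial_{He_i}X,e_i\rangle
\]
is, up to $O(\sqrt r)$, a sum of derivatives of the components of $X|_\Delta$ in constant directions of the graph coordinate $v$. Since $X$ vanishes on $\partial\Delta$, this sum has integral zero with respect to $dv$. The average of $\tr(DX\,\pi^s_x\Pi)$ over $\Delta$ is thus $O(r^c)$, and \eqref{eq:var} follows.

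We now follow the usual proof of the monotonicity formula \cite{Al}. Let $\Theta(r)=r^{-k}\int\zeta(|y-x|/r)\,d\mu(y)$. Since $\zeta'\le0$, we have $\tr(DX\,\Pi)\ge k\zeta+\zeta'|y-x|/r$. The integral of the right side is $-r^{k+1}\Theta'(r)$. So \eqref{eq:var} gives
\[
\Theta'(r)\ge-Cr^{c-1}\Theta(2r).
\]
Fix a small $r_0$, and let $\Theta^*$ be the supremum of $\Theta$ on $[r,2r_0]$. Integrating gives $\Theta^*\le r_0^{-k}+Cr_0^c\,\Theta^*$. Hence $\Theta\le2r_0^{-k}$, which is the upper bound.

Integrating again gives $\Theta(r)\ge\Theta(0^+)-Cr^c$. By Lemma \ref{lem:form}, $\mu$ has density at least $\delta$ with respect to $k$-dimensional Hausdorff measure on a rectifiable set. So $\Theta(0^+)$ is bounded below, uniformly for a.e.\ $x$. This is the lower bound.
\end{proof}

\subsection{Separation of sheets}

\begin{lemma}\label{lem:sep}
For all large $m$ there is $\delta_m>0$ such that any two distinct elements $(p,P_1),(p,P_2)\in Z^m$, of slope at most $1$ and lying over the same point $p\in\R^k$, are at distance at least $\delta_m$.
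\end{lemma}

\begin{proof}
There is nothing to prove if $k=d$. Otherwise we apply Proposition \ref{prop:main} to $\cZ=Z^1$.

Let $B$ be a ball of radius $R$, and let $(y,V)\in Z^1$ be based in $B$. By Lemma \ref{lem:move} with $m=1$, the $R$-disc about $y$ in $y+V$ lies within $\rho=CR^2$ of $\supp\mu$. By Proposition \ref{prop:ahlfors}, $\supp\mu\cap3B$ is covered by $C(R/\rho)^k$ balls of radius $\rho$. By Lemma \ref{lem:count}, $Z^1$ is $(\frac12,\eps)$-sparse for every $\eps>0$.

Over $Z^1$ the bundle $\cN$ is equivariantly isomorphic to $N(V)\subset TM$, with bounded distortion. Since $\nu$ and $\check\nu$ are uniformly expanding, $\tau=\frac12(\nu^n+\check\nu^n)$ satisfies $\varphi_\tau\ge1$ on $Z^1$ when $n$ is large. As $Z^1$ is invariant, we have $Z^1\subset\cZ_t$ for all small $t$. Proposition \ref{prop:main} gives $a>0$ with
\begin{equation}\label{eq:rare}
\mu(X_t)\le t^a\quad\text{for all small $t$.}
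\end{equation}

Let $a(m+1)>k$, and suppose that $P_1\ne P_2$ are very close. The quantity $r^{-m-1}\sup_{B(p,r)}|P_1-P_2|$ tends to infinity as $r\to0$. So it equals $8C_*$ for some $r$, and $r$ tends to $0$ with the distance between $P_1$ and $P_2$. On some ball $B'\subset B(p,r)$ of radius $cr$ we have $|P_1-P_2|\ge4C_*r^{m+1}$.

For $q\in B'$, apply Lemma \ref{lem:move} to both jets. We get $(q,Q_1),(q,Q_2)\in Z^m$ whose base points $x_i=(q,Q_i(q))$ satisfy
\[
2C_*r^{m+1}\le|Q_1(q)-Q_2(q)|\le10C_*r^{m+1}.
\]
The displacement from $x_2$ to $x_1$ is vertical, hence uniformly transverse to the tangent plane of $(q,Q_2)$. So the ball $B(x_1,cr^{m+1})$ lies in $X_t$, where $t=Cr^{m+1}$.

Let $q$ range over a maximal $r^{m+1}$-separated subset of $B'$. The resulting balls are disjoint if $c$ is small, and they are centered on $\supp\mu$. Proposition \ref{prop:ahlfors} gives $\mu(X_t)\ge cr^k$. For small $r$ this contradicts \eqref{eq:rare}.
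\end{proof}

\subsection{Conclusion of the proof}

Fix $m$ as in Lemma \ref{lem:sep} and put $Y=Z^m$. By Lemmas \ref{lem:move} and \ref{lem:sep}, a neighborhood of any point of $Y$ has the form $\{(q,Q_q):q\in O\}$, with $O\subset\R^k$ open. By uniqueness, the polynomials $Q_q$ satisfy the estimate of Lemma \ref{lem:move} for all nearby pairs of points. By the converse of Taylor's theorem, they are the Taylor polynomials of the $C^m$ function $\Phi(q)=Q_q(q)$.

The same holds for every $m'>m$, and $Z^{m'}$ projects onto $Z^m$ by compactness. By uniqueness again, $\Phi$ coincides near each point with a $C^{m'}$ function. So $\Phi$ is $C^\infty$.

Thus $Y$ is a closed $C^\infty$ manifold of dimension $k$ on which $\Gamma$ acts. The projection $\iota\colon Y\to M$ is an equivariant immersion with image $\supp\mu$, and $\iota^*\alpha$ vanishes nowhere. Two local sheets have the same jets at almost every point where they meet, so $\iota$ is injective off a null set.

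By Lemma \ref{lem:form}, $\mu$ is the image of the restriction of $|\iota^*\alpha|$ to a measurable set $Y'\subset Y$. By the lower bound in Proposition \ref{prop:ahlfors}, $Y'$ has positive lower density at almost every point of $Y$. So $Y'$ has full measure. The last assertion of the theorem follows from Lemma \ref{lem:form}(2) by continuity.\qed

\section{Proofs of remaining results}

\subsection{Proof of Theorem \ref{thm:C}}

We return to the original measure $\nu$. The deduction follows the scheme of \cite{BQ3,EMM}, and (3) is the analogue of the theorem of Mozes and Shah \cite{MS}.

\begin{lemma}\label{lem:marg}
Let $\mu$ be an ergodic stationary measure. There is a closed set $\mathcal M_\mu$ of probability measures on $M$, each giving zero mass to $\supp\mu$, which contains
\begin{enumerate}
\item every stationary measure giving zero mass to $\supp\mu$;
\item every limit point of $\frac1N\sum_{n<N}\nu^n*\delta_x$, for $x\notin\supp\mu$.
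\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k<d$. Let $N\to Y$ be the invariant normal bundle $N(V)$, which is all of $TM$ over $Y$ when $k=0$. The map $e(y,w)=\exp_{\iota(y)}w$ is a local diffeomorphism near the zero section of $N$. For small $\delta,t>0$ put
\[
u(x)=\sum_{e(y,w)=x,\ |w|<\delta}|w|^{-t}.
\]
The number of terms is bounded. The function $u$ is lower semicontinuous, and it is infinite exactly on $\supp\mu$.

Let $n$ be as in (H2). Near the zero section, each $f\in\supp\nu^n$ lifts through $e$ to a map sending $w$ to a vector of length $|Df\,w|+O(|w|^2)$. The terms of $u(fx)$ with $|w|\le\delta/C$ come in this way from distinct terms of $u(x)$, and the other terms are bounded. By uniform expansion we may choose $t$, and then $\delta$, so that
\[
\int u(fx)\,d\nu^n(f)\le\vartheta u(x)+C,\qquad\vartheta<1 .
\]
Hence there is $C'$ with $\limsup_j\int u\,d(\nu^j*\delta_x)\le C'$ for every $x\notin\supp\mu$. Let $\mathcal M_\mu=\{\eta:\int u\,d\eta\le C'\}$. This set is closed, and (2) follows. For (1), apply stationarity and Fatou's lemma to $\min(u,T)$, and let $T\to\infty$.
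\end{proof}

Let $\mu$ and $\mu'$ be ergodic stationary measures. Either $\supp\mu'\subset\supp\mu$, or $\mu'(\supp\mu)=0$ and so $\mu'\in\mathcal M_\mu$. Since $\mu\notin\mathcal M_\mu$, the first case holds whenever $\mu'$ is close to $\mu$. If in the first case the dimensions agree, then $\mu'\ll\mu$, and so $\mu'=\mu$. Thus an ergodic measure is determined by its support, and the ergodic measures of each dimension form a discrete set. There are therefore countably many, and every stationary measure has the form $\sum c_i\mu_i$ with $c_i>0$ and $\mu_i$ ergodic.

Let $\sum c_i\mu_i$ be a limit point of $\frac1N\sum_{n<N}\nu^n*\delta_x$. By Lemma \ref{lem:marg}, $x\in\supp\mu_i$ for each $i$. Hence $\overline{\Gamma x}\subset\supp\mu_i\subset\overline{\Gamma x}$. So there is a single $\mu_i$, and it is determined by $x$. This proves (1) and (2).

Let ergodic measures $\mu'_j$ converge to $\sum c_i\mu_i$. For each $i$ the limit lies outside $\mathcal M_{\mu_i}$, so $\supp\mu'_j\subset\supp\mu_i$ for large $j$. It follows that all the $\mu_i$ have the same support, so there is only one. This proves (3).

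The ergodic measures carried by a closed invariant set form a compact set. Each of them has a neighborhood in this set consisting of measures whose supports lie in its own. A finite subcover, together with (1), gives (4).\qed

\subsection{Proofs of the corollaries}\label{sec:cor}

The null planes of a given dimension form a compact invariant set. By the usual averaging argument, (H2) holds as soon as $\iint\log\Jac(Df|P)\,d\nu\,d\eta(P)>0$ for every ergodic stationary measure $\eta$ on each of these sets.

\begin{proof}[Proof of Corollary \ref{cor:symp}]
Let $\cA$ consist of the powers of the symplectic form $\omega$. A plane $P$ is null exactly when the kernel $P_0$ of $\omega|_P$ is non-zero. Let $\eta$ be as above. The quotient $P/P_0$ has an invariant symplectic form, so the sum of its exponents is zero. The plane $P_0$ is isotropic, so under the hypothesis of (a) the sum of its exponents is positive. Thus (H2) holds for $\nu$ and $\check\nu$. Part (a) follows from Theorem \ref{thm:A} and Lemma \ref{lem:form}, with $\alpha$ a multiple of $\omega^{k/2}$.

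Every isotropic plane lies in a Lagrangian, so the hypothesis of (b) implies that of (a). Since $TM/L\cong L^*$ for Lagrangian $L$, it also gives (H1), with $\cL$ the set of all Lagrangian planes. Theorems \ref{thm:B} and \ref{thm:C} apply.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:join}]
Condition (H1) holds with $\cL$ the set of products of lines. Let $\omega_i$ be the area form of $M_i$, and let $\cA$ consist of the forms $\omega_I=\bigwedge_{i\in I}\omega_i$ for non-empty $I$.

Let $\eta$ be as above, and filter $P$ by the subspaces $P\cap(TM_1\oplus\dots\oplus TM_i)$. The $i$th quotient is an invariant subbundle of $TM_i$ over $\eta$. The sum of its exponents is positive if it is a line, and zero otherwise. Suppose that no quotient is a line, and let $I$ be the set of indices at which the quotient is a plane. Then $P$ projects isomorphically onto $\bigoplus_{i\in I}TM_i$, so $\omega_I|_P\neq0$ and $P$ is not null. This proves (H2). For $q=1$, the countability of the set of ergodic measures shows that area is ergodic, and that every other ergodic measure is finitely supported.

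Let $q=2$ and let $\mu=\iota_*m$ be ergodic. Its dimension is $0$, $2$ or $4$, and in the last case it is the product measure. In dimension $2$, each $\iota^*\omega_i$ vanishes identically or nowhere, by Theorem \ref{thm:B}. If the $i$th marginal of $\mu$ is area, Sard's theorem excludes the first possibility. So $Y\to M_i$ is a finite covering. This proves (a).

For (b), let $\mu$ be the lift of the area of $M_1$ to the graph of the given map $h$. It is ergodic and has dimension $2$. The covering $Y\to M_1$ has degree one, because $\iota$ is injective off a null set. So $h$ agrees almost everywhere with a smooth map, and $h^*\omega_2$ is a constant multiple of $\omega_1$. If the constant is non-zero, $h$ is a covering. If it is zero, the image of area under $h$ is singular and ergodic, hence finitely supported, and $h$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
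Let $\Omega$ be the holomorphic $2$-form. Take for $\cL$ the set of complex lines, and let $\cA=\{\operatorname{Re}\Omega,\operatorname{Im}\Omega,\Omega\wedge\bar\Omega\}$. The derivative is conformal on a complex line $L$, and $TM/L\cong L^*$. So uniform expansion gives (H1).

The null planes are the real lines, the complex lines and the real $3$-planes. The first two kinds are expanded by hypothesis. So is the third, because the invariant forms give equivariant isomorphisms $\bigwedge^3TM\cong T^*M\cong TM$. Thus (H2) holds.

By Theorem \ref{thm:B}, an ergodic stationary measure has dimension $0$, $2$ or $4$. In dimension $2$ the form $\iota^*\Omega$ vanishes nowhere, so the surface is totally real. Theorem \ref{thm:C} gives the orbit closures.
\end{proof}

\end{document}
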